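# On the realization of types in the cohomology of local Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We cut an arbitrary basic local Shimura variety into bounded tubes indexed by points of the Bruhat–Tits building of $G_b$. We prove that the contribution of any pair of supercuspidal representations is carried by the tubes over a single point, where it appears through the types of the two representations. This answers a question of Harris with no restriction on the group, the prime or the representations. Along the way, we develop a notion of polystability for representations of Moy–Prasad groups that makes sense over the maximal unramified extension.

## Introduction

### 0.1. Background

Supercuspidal representations are constructed by compact induction from types, and they occur in the cohomology of local Shimura varieties. Harris asked whether the two descriptions meet in geometry: can the types be found in the cohomology of suitable analytic subspaces [Har02, Question 9]?

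The known answers treat one family of types at a time. In the Lubin–Tate tower, special affinoids were found by Yoshida [Yos10], Boyarchenko–Weinstein [BW16], Imai–Tsushima [IT20, IT21] and Tokimoto [Tok20]. Takaya extended the method to general unramified data, first in depth zero [Tak25] and then around unramified CM points in positive depth [Tak26]. Each construction starts from an explicit type and produces a subrepresentation of the cohomology. That the rest of the space contributes nothing is known geometrically in a few cases, such as the Lubin–Tate curve for odd $p$ [Wei16] and the first Drinfeld covering [Wan14].

We give one construction that works for all types and accounts for their whole contribution.

### 0.2. Tubes over points of the building

Let $(G,b,\mu)$ be a basic local Shimura datum over $F=\mathbb Q_p$ with reflex field $E$. The group $G$ is arbitrary, so groups over finite extensions are included by Weil restriction. Let $\mathcal M_\infty$ be the local Shimura variety at infinite level over $\mathbb C_p$.

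The reduced building $\breve{\mathcal B}$ of $G$ over $\breve F$ contains the buildings $\mathcal B$ and $\mathcal B_b$ of $G$ and $G_b$ as closed convex subsets. Let $\mathrm{pr}\colon\breve{\mathcal B}\to\mathcal B_b$ be the nearest-point projection. For $y\in\mathcal B$, let $X\subset G(\breve F)/G(\breve F)_{y,0}$ be the affine Deligne–Lusztig variety, and put
$$X(z,r)=\{g\in X\mid \mathrm{pr}(gy)=z,\ d(gy,z)=r\},\qquad z\in\mathcal B_b,\ r\ge0 .$$
Let $\mathcal W(y,z,r)\subset\mathcal M_\infty$ be the tube of $X(z,r)$.

These locally closed subspaces partition $\mathcal M_\infty$, and only finitely many $r$ occur. Each is bounded modulo the center and stable under $G_y\times G_{b,z}\times W_E$, where $G_y$ and $G_{b,z}$ are the stabilizers of $y$ and $z$. Its distinct $G_b(F)$-translates are disjoint.

For irreducible representations $\pi_0$ of $G_y$ and $\rho_0$ of $G_{b,z}$, we write $V[\pi_0\boxtimes\rho_0]$ for the sum of the isotypic parts of $V$, under the two parahoric subgroups, that occur in $\pi_0\boxtimes\rho_0$.

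**Theorem 1** (Proposition 3.4 and Theorem 5.5). *Let $\pi$ and $\rho$ be irreducible supercuspidal representations of $G(F)$ and $G_b(F)$. There are presentations*
$$\pi=\operatorname{cInd}_{G_y}^{G(F)}\pi_0,\qquad \rho=\operatorname{cInd}_{G_{b,z}}^{G_b(F)}\rho_0,$$
*depending only on $\pi$ and $\rho$ respectively, and a $G_y\times G_{b,z}\times W_E$-equivariant spectral sequence, with one column for each $r$,*
$$\bigoplus_r H^i_c(\mathcal W(y,z,r),\overline{\mathbb Q}_\ell)[\pi_0\boxtimes\rho_0]\ \Longrightarrow\ H^i_c(\mathcal M_\infty,\overline{\mathbb Q}_\ell)[\pi_0\boxtimes\rho_0].$$
*In particular, if $\pi\boxtimes\rho\boxtimes\mathcal R$ is an irreducible subquotient of $H^i_c(\mathcal M_\infty)$, then $\pi_0\boxtimes\rho_0\boxtimes\mathcal R$ is a subquotient of $H_c^i(\mathcal W(y,z,r))$ for some $r$.*

When $G$ is semisimple, the abutment is $\pi_0\boxtimes\rho_0\boxtimes\operatorname{Hom}(\pi\boxtimes\rho,H^i_c(\mathcal M_\infty))$. There is no condition on $p$ or on the $L$-parameters, and the theorem covers all degrees.

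The duality isomorphism [SW20, §23.3] exchanges the roles of $G$ and $G_b$, and gives subspaces with disjoint $G(F)$-translates. This is the relevant version for the Lubin–Tate tower, where $\mathcal B_b$ is a point. The special affinoid of [Tak25] lies in the tube of a single point of $X$, so its preimage lies in one of our subspaces.

In Section 2 we define *polystable* irreducible representations of the pro-unipotent radical $G_{y,0+}$. Every nonzero smooth representation of $G(F)$ contains one, for some $y$. Theorem 1 is deduced from the following.

**Theorem 2** (Theorem 5.4). *Let $\tau$ and $\tau'$ be irreducible representations of $G_{y,0+}$ and $G_{b,z,0+}$ such that $\tau\boxtimes\tau'$ occurs in $H^i_c(\mathcal W(y,z,r))$. If $\tau$ is polystable, then so is $\tau'$.*

When the type has no continuous symmetries, only $r=0$ contributes. This includes the characters defined by the stable functionals of Reeder–Yu [RY14].

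**Corollary 3** (Corollary 5.6). *Let $\tau$ be polystable, and suppose that its packet (Lemma 1.4) is fixed by no noncentral cocharacter. Then*
$$H_c^i(\mathcal M_\infty)[\tau]\cong\bigoplus_z H^i_c(\mathcal W(y,z,0))[\tau],$$
*and each $\mathcal W(y,z,0)$ is a disjoint union of tubes of closed points.*

In one respect our results are weaker than the explicit ones above. We do not show that the tubes contain affinoids with good reduction, and we do not compute the Weil group representations. Nor do we prove that the spectral sequence always degenerates.

### 0.3. Polystable representations

The points $gy$ are usually rational for neither $G$ nor $G_b$, so we must compare types over $\breve F$. For this we replace representations of Moy–Prasad groups by the minimal idempotents of Boyarchenko–Drinfeld [BD14]. At each level of the filtration, the extensions of a given idempotent form an affine variety. Polystability asks for a closed orbit in this variety at every level.

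Closed orbits are used twice. First, level structures are solutions of a Lang equation over the tilt, as in [Tak25], and closedness controls their degeneration. It forces $\tau'$ to be linked to a conjugate of $\tau^\vee$ along the segment from $z$ to $gy$. Second, if $\tau'$ were not polystable, Kempf's optimal cocharacter would point from $z$ into $\mathcal B_b$ at an acute angle to this segment. This is impossible because $z$ is the nearest point.

The use of invariant theory to move a type in the building goes back to Moy–Prasad [MP94]; see also [RY14] and [Fin21]. Compact induction of all supercuspidal representations, for every $p$, appears in the recent preprints [Typ26] and [Con26], which work with "balanced" pairs and an "opposition" condition. We do not claim it as new. We need it for our geometric notion, which we have not compared with theirs, so Section 3 includes a proof.

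### The structure of the paper

Section 1 develops Clifford theory for minimal idempotents. Section 2 introduces polystability and proves the projection property. Section 3 constructs the types. Section 4 studies degenerating characters. Section 5 proves the main theorems.

### Notation

Let $k=\mathbb F_p$, let $\sigma$ be the Frobenius of $\breve F$, and let $\sigma_b=\operatorname{Ad}(b)\sigma$. Fix a prime $\ell\ne p$. Representations are smooth and over $\overline{\mathbb Q}_\ell$. Varieties and groups in characteristic $p$ are taken up to perfection. We write ${}^gH=gHg^{-1}$. The metric on $\breve{\mathcal B}$ comes from an integral inner product on cocharacters that is invariant under the Weyl group and Frobenius.

For $x\in\breve{\mathcal B}$, let $\mathbf G_{x,t}$ be the connected pro-algebraic $\bar k$-group with points $G(\breve F)_{x,t}$. On tori we use the minimal congruent filtration; see [KP23, Chapter 13 and Appendix B]. Put
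$$\mathbf K_x=\mathbf G_{x,0+},\qquad \mathsf G_x=\mathbf G_{x,0}/\mathbf K_x,\qquad V_t=\mathbf G_{x,t}/\mathbf G_{x,t+}\quad(t>0).$$
The group $V_t$ is central in $\mathbf K_x/\mathbf G_{x,t+}$. The fixed points of $\sigma$ and $\sigma_b$ are denoted $G_{x,t}$ and $G_{b,x,t}$. Everything proved for $(G,\sigma)$ in Sections 1–3 also applies to $(G_b,\sigma_b)$.

## 1. Packets of unipotent groups

### 1.1. Generalities

In this section, we set up a substitute for irreducible representations over $\bar k$.

Let $N$ be a connected unipotent group. Let $D(N)$ be the bounded constructible derived category, with compactly supported convolution $*$. Complexes on subgroups are extended by zero. A *packet* of $N$ is an isomorphism class of minimal closed idempotents in the conjugation-equivariant category $D_N(N)$. Packets commute with every object of $D(N)$.

**Theorem 1.1** ([BD14, §1]).

1. *Distinct packets have zero convolution. Every nonzero $A\in D(N)$ satisfies $e*A\neq0$ for some packet $e$.*
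2. *For a packet $e$, the category $eD_N(N)$ is the bounded derived category of a fusion category with unit $e$.*

Multiplicative local systems on $N$ are called *characters*. They form the Serre dual $N^*$, and after a shift they are packets. Conjugation, and twisting by characters, permute the packets. The stabilizers of these actions are constructible by (1), hence are closed subgroups. A packet of a pro-unipotent group means a packet inflated from a finite-dimensional quotient by a connected subgroup.

**Lemma 1.2.** *Let $e$ be a packet of $N\subset N'$. Let $A,B\in D(N')$, with one of them supported on $N$. If $A*e\ne0$ and $e*B\ne0$, then $A*e*\delta_n*B\neq0$ for some $n\in N$.*

*Proof.* By symmetry let $A\in D(N)$. After a right translation, $A*e$ has nonzero stalk at $1$. Its $!$-average $c$ under conjugation lies in $eD_N(N)$ and has nonzero stalk at $1$. If all $A*e*\delta_n*B$ vanish, then $c*B=0$ by base change. But $e$ is a direct summand of $c^\vee*c$, so $e*B=0$, a contradiction. ∎

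For a connected subgroup $H\subset N$ and packets $f$ of $H$ and $e$ of $N$, write $f\le e$ if $f*e\neq0$. By Theorem 1.1, every packet has packets above it and below it.

**Lemma 1.3.** *Let $H\subset H'\subset N$ be connected.*

1. *We have $f\le e$ if and only if $f\le f'\le e$ for some packet $f'$ of $H'$.*
2. *If $H$ is normal, the packets of $H$ below $e$ form one $N$-orbit.*
3. *If moreover $N/H$ is commutative, the packets above $f$ form one $(N/H)^*$-orbit.*

*Proof.* (1) If $f*e\ne0$, apply Theorem 1.1 on an $H'$-coset to find $f'$ with $f'*f*e\neq0$. Conversely, Lemma 1.2 gives $f*f'*\delta_h*e\ne0$ for some $h$, so $f*e\ne0$.

(2) If $f_1,f_2\le e$, then $f_1*\delta_n*f_2\neq0$ for some $n$, so $f_1={}^nf_2$.

(3) Let $f\le e,e'$. Choose a coset $q\in N/H$ with $e|_q*f\neq0$. Lemma 1.2, applied to $f$ and a translate of $e|_q$, gives $e|_q*e'\neq0$. By the Fourier–Deligne transform in $q$, we have $(e\otimes\chi)*e'\neq0$ for some $\chi\in(N/H)^*$. ∎

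Suppose that $N$ has a Frobenius $\sigma$. The group $N^\sigma$ acts on the Lang covering $u\mapsto u\sigma(u)^{-1}$ by $u\mapsto u\gamma^{-1}$. For a representation $\tau$ of $N^\sigma$, let $\mathcal L_\tau$ be its multiplicity sheaf in the direct image of the constant sheaf. This attaches a character of $N^\sigma$ to each $\sigma$-stable character of $N$.

**Lemma 1.4.** *If $\tau$ is irreducible, there is a unique packet $e_\tau$ with $e_\tau*\mathcal L_\tau\ne0$. It is $\sigma$-stable. If $H$ is connected and $\sigma$-stable, and $\tau_1$ is a constituent of $\tau|_{H^\sigma}$, then $e_{\tau_1}\le e_\tau$.*

*Proof.* The complexes equivariant under $\sigma$-conjugation form the derived category of representations of $N^\sigma$, which is semisimple. If $e*\mathcal L_\tau\neq0$, the map $\mathcal L_\tau\to e*\mathcal L_\tau$ is nonzero and hence split injective. So $e*\mathcal L_\tau\cong\mathcal L_\tau$, which gives uniqueness and $\sigma$-stability. Finally, $\mathcal L_{\tau_1}$ is a summand of $\mathcal L_\tau|_H$. ∎

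### 1.2. Chains of characters

Let $\eta$ be a character of a connected subgroup $H\subset N$, and let $N'$ be the normalizer of $(H,\eta)$. The pair is *admissible* if:

- the group $Q=N'^\circ/H$ is commutative, and the commutator map $Q\to Q^*$ defined by $\eta$ has finite kernel;
- (M) for every $n\notin N'$, the characters $\eta$ and ${}^n\eta$ differ on $(H\cap{}^nH)^\circ$.

Induction from $N'$ attaches a packet $e$ to an admissible pair [BD14]. By (M) we have $e*\eta\cong\eta$, so $e$ is the only packet above $\eta$.

The next construction is the reduction process of [Boy10, BD14], arranged so that no subgroup has to be chosen.

**Construction 1.5.** Let $K=N_1\supset\dots\supset N_m=1$ be connected normal subgroups, and let $e$ be a packet of $K$. We build an increasing sequence of pairs $(H_i,\eta_i)$ below $e$. Start with the trivial pair, and run through the stages $t=m-1,\dots,1$.

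At stage $t$, let $N'$ be the normalizer of $(H_i,\eta_i)$ in $N_t$, and let $Q=N'^\circ/H_i$.

- If $Q$ is not commutative, let $H_{i+1}/H_i$ be the last nontrivial term of its lower central series.
- If $Q$ is commutative, let $H_{i+1}/H_i$ be the identity component of the kernel of $Q\to Q^*$. If this group is trivial, pass to the next stage instead.

In both cases the commutator pairing vanishes on $H_{i+1}$. In the first case this is because $Q\to(H_{i+1}/H_i)^*$ kills $[Q,Q]$. So $\eta_i$ extends to a character $\eta_{i+1}\le e$ of $H_{i+1}$ [BD14, Corollary 4.9].

We call the result $\mathfrak c$ a *chain for $e$*, and write $\mathfrak c_t$ for the part built by the end of stage $t$.

An element fixing the first $i$ terms normalizes $H_{i+1}$. Looking at the first term that an element moves, we see that every term satisfies (M) in $K$. So the last term of $\mathfrak c_t$ is admissible for $N_t$ and determines a packet of $N_t$. The construction commutes with automorphisms preserving the filtration. Up to stage $t$, it also commutes with twisting by $K$-invariant characters of a commutative quotient of $N_t$.

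**Lemma 1.6.**

1. *Two chains $\mathfrak c_t,\mathfrak c_t'$ are $K$-conjugate if and only if their packets are.*
2. *An irreducible representation $\tau$ of $K^\sigma$ contains the last character of some $\sigma$-stable chain for $e_\tau$.*
3. *If $e$ is $\sigma$-stable, the number of irreducible representations of $K^{\sigma^n}$ with packet $e$ is nonzero and bounded independently of $n$.*
4. *Let $B$ be a common connected subgroup of $K$ and $K'$. Let $(H,\eta)$ and $(H',\eta')$ be admissible pairs with packets $e$ and $e'$. If $\eta=\eta'$ on $(H\cap B\cap H')^\circ$, then some packet of $B$ lies below both $e$ and $e'$.*

*Proof.* (1) Suppose that the packets are equal and the first $i$ terms agree. By Lemma 1.2, $\eta_{i+1}*{}^n\eta'_{i+1}\neq0$ for some $n$. So these characters agree on the connected intersection of their groups. By (M), $n$ fixes the first $i$ terms, and then ${}^n\eta'_{i+1}=\eta_{i+1}$.

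(2) The extensions of $\eta_i$ form a torsor under the connected group $(H_{i+1}/H_i)^*$. By Lang's theorem, the $\sigma$-stable ones give all extensions of the corresponding character to $H_{i+1}^\sigma$. Choose one that occurs in $\tau$.

(3) Let $N'$ be the stabilizer of a chain for $e$. By (1), the $\sigma^n$-stable chains form between $1$ and $|\pi_0(N')|$ conjugacy classes. By (M), the irreducible representations containing a given $\eta$ are induced from those of its normalizer that contain $\eta$. Their number is bounded because $Q\to Q^*$ has finite kernel.

(4) The stalk of $\eta|_B*\eta'|_B$ at $1$ is nonzero. Choose a packet $f$ of $B$ that does not kill this complex. Then $\eta*f\neq0$ and $f*\eta'\neq0$, so $f\le e$ and $f\le e'$. ∎

### 1.3. Split packets

Let $\mathbb G_m$ act on $N$. Then $N=N^-N^0N^+$, where $N^0$ is the fixed subgroup and $N^\pm$ are the subgroups of positive and negative weights. Let $1_\pm$ be the trivial packet of $N^\pm$. For a packet $f$ of $N^0$, let $f^\pm$ be its inflation to $N^0N^\pm$.

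Call $e$ *positive* if $1_+\le e$, *negative* if $1_-\le e$, and *split* if it is both. The next lemma is the analogue of a known fact for profinite groups [Dat09, CMO19].

**Lemma 1.7.** *For each $f$ there is a unique packet $e(f)$ above both $f^+$ and $f^-$. Every split packet has this form. If $f_1^+\le e$ and $f_2^-\le e$, then $f_1=f_2$.*

*Proof.* The functor $A\mapsto1_+*A*1_-$ identifies $D(N^0)$ with the complexes on $N$ that are left $N^+$-invariant and right $N^-$-invariant. By Lemma 1.2 and $N=N^+N^0N^-$, the conditions $f_1^+\le e$ and $f_2^-\le e$ hold together exactly when $f_1^+*f_2^-*e\neq0$. This forces $f_1=f_2$. Theorem 1.1 gives the existence of $e(f)$, and Lemma 1.3(1) shows that every split packet arises.

For uniqueness, write $1_+*e*1_-=1_+*c_e*1_-$. If $e\neq e'$, then $c_e*\delta_n*c_{e'}=0$ for all $n\in N^0$. By Lemma 1.2, one of $c_e*f$ and $c_{e'}*f$ vanishes. ∎

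**Lemma 1.8.** *Let $\mathbb G_m$ act on $K$, and let $N\subset K$ be connected, normal and stable.*

1. *A $K$-orbit of packets of $N$ that contains a negative packet and a packet above $f^+$ contains $e(f)$. The same holds with the signs exchanged.*
2. *The packets $e(f)$ and $e(f')$ are $K$-conjugate if and only if $f$ and $f'$ are $K^0$-conjugate.*
3. *If $f\le g$ for a packet $g$ of $K^0$, then $e(f)\le e(g)$.*

*Proof.* Conjugation by $K^\pm$ preserves $f^\pm$. Suppose that $f^+\le e$ and that ${}^ke$ is negative, with $k=k^-k^0k^+$. Then ${}^{k^+}e$ is negative and above $f^+$, so it equals $e(f)$. This proves (1). It also shows that ${}^ke$ lies above $({}^{k^0}f)^-$, which gives (2). For (3), apply (1) to the orbit of packets below $e(g)$. ∎

Suppose that the action is defined over $k$. Call an irreducible representation $\tau$ of $N^\sigma$ *split* if it has nonzero invariants under both $N^{+,\sigma}$ and $N^{-,\sigma}$. The argument of Lemma 1.7, carried out in the group algebra, shows that split representations correspond bijectively to irreducible representations of $N^{0,\sigma}$. Both spaces of invariants realize the corresponding representation, and averaging maps each isomorphically onto the other.

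**Proposition 1.9.** *If $e_\tau$ is split, then $\tau$ is split.*

*Proof.* Write $e=e_\tau=e(f)$ and induct on $\dim N$. Choose a connected normal subgroup $N'$, stable under $\sigma$ and $\mathbb G_m$, such that $Q=N/N'$ is nontrivial, commutative, and equal to one of $Q^-,Q^0,Q^+$.

If $Q=Q^0$, all packets of $N'$ below $e$ are split and $N'^\pm=N^\pm$, so induction applies. By symmetry, assume $Q=Q^+$.

Let $e'\le e$ be the split packet of $N'$ attached to $f$. Let $Q_1\subset Q$ be the stabilizer of $e'$, and let $S\subset Q^*$ be the stabilizer of $e$. Both are $\mathbb G_m$-stable, hence connected.

We claim that $S$ is trivial on $Q_1$. Choose an irreducible representation of $N^{0,\sigma^n}$ with packet $f$. Let $\tau_n$ and $\tau_n'$ be the corresponding split representations of $N^{\sigma^n}$ and $N'^{\sigma^n}$. They have packets $e$ and $e'$. Comparing $N^-$-invariants shows that $\tau_n'$ occurs exactly once in $\tau_n$. So $\tau_n\otimes\chi$ determines the restriction of $\chi$ to the stabilizer $I_n\subset Q_1^{\sigma^n}$ of $\tau'_n$. By Lemma 1.6(3), the index of $I_n$ is bounded, and so is the number of restrictions of elements of $S^{\sigma^n}$ to $I_n$. Thus $S$ has finite image in $Q_1^*$, and the claim follows from connectedness.

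By Lang's theorem, $\tau$ has a constituent $\tau'$ on $N'^\sigma$ with packet $e'$. It is split by induction. Hence $\tau\otimes\chi$ is split for some character $\chi$ of $Q^\sigma$. The packet $e\otimes\chi$ is then split and above $f^-$, so $\chi\in S$. Now $\tau$ is induced from the stabilizer of $\tau'$, on which $\chi$ is trivial by the claim. So $\tau\cong\tau\otimes\chi$. ∎

## 2. Polystable packets

### 2.1. Definition

In this section, we introduce polystability and study it along segments of $\breve{\mathcal B}$.

For $t>0$, let $\mathcal T_t(x)$ be the set of $\mathbf K_x$-orbits of packets of $\mathbf G_{x,t}$. The level $0+$ means any sufficiently small $t$. By Lemma 1.3, each $\theta\in\mathcal T_t(x)$ has restrictions $\theta_s\in\mathcal T_s(x)$ for $s\ge t$, and these are trivial for large $s$. Inductions on the level will descend through the finitely many relevant jumps.

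Let $\mathsf H_s\subset\mathsf G_x$ be the stabilizer of $\theta_s$. Let $A_s\subset\mathcal T_s(x)$ be the set of elements restricting to $\theta_{s+}$. By Lemma 1.3(3), we have $A_s\cong V_s^*/S$ for a closed subgroup $S$. It is an affine variety, homogeneous under the algebraic group $V_s^*\rtimes\mathsf H_{s+}$.

**Definition 2.1.** The element $\theta$ is *polystable* if the $\mathsf H_{s+}$-orbit of $\theta_s$ is closed in $A_s$ for every $s\ge t$. An irreducible representation $\tau$ of $G_{x,t}$ is polystable if the orbit of $e_\tau$ is.

We use the following facts about a connected reductive group $\mathsf H$ acting on an affine variety with a point $v$. They are insensitive to perfection. Limits are taken as the parameter tends to $0$.

- **(I1)** If $\mathsf Hv$ is closed, the identity component of the stabilizer is reductive [Ric77]. So the groups $\mathsf H_s^\circ$ of a polystable element are reductive.
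- **(I2)** If $\mathsf Hv$ is closed and $v'=\lim\lambda(a)v$ exists, then $v'=uv$ for some $u\in R_u(P_\lambda)$ [BMRT13, Theorem 3.3]. If the data are defined over $k$, we can take $u$ rational, because the stabilizer of $v'$ in $R_u(P_\lambda)$ is connected.
- **(I3)** If $\lambda$ fixes $v$, then $\mathsf Hv$ is closed if and only if $Z_{\mathsf H}(\lambda)v$ is [BHMR17, §5].
- **(I4)** Suppose that $\mathsf Hv$ is not closed and the data are defined over $k$. There is a rational cocharacter $\nu$ along which $v$ has a limit with closed orbit, and which has the following property. If $\lambda$ is any cocharacter with such a limit, and $\nu,\lambda$ are conjugated into a common torus by elements of $R_u(P_\nu)$ and $R_u(P_\lambda)$ respectively, then $\langle\nu,\lambda\rangle>0$.

For (I4), take Kempf's optimal cocharacter [Kem78]. It maximizes $a(\nu)/\|\nu\|$, where $a$ is the order of contact with the closed orbit in $\overline{\mathsf Hv}$. On a torus, $a$ is a minimum of linear forms, so $a(\nu+\epsilon\lambda)\ge a(\nu)+\epsilon a(\lambda)$. Since $a(\lambda)>0$, maximality gives $\langle\nu,\lambda\rangle>0$.

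### 2.2. Directions

A *direction* at $x$ is a real cocharacter $\lambda$ of a maximal $\breve F$-split torus whose apartment contains $x$. It defines a Levi subgroup $M$ and unipotent radicals $U^\pm$. We normalize signs so that, for $x'=x+\lambda$ and $t\geq0$,
$$U^+_{x,t}\subset U^+_{x',t+},\qquad U^-_{x',t}\subset U^-_{x,t+}.\tag{2.1}$$
Replacing $\lambda$ by an integral cocharacter with the same signs on the roots gives a $\mathbb G_m$-action on $\mathbf G_{x,t}$. Every cocharacter of $\mathsf G_x$ lifts to a direction, uniquely up to $\mathbf K_x$-conjugacy, and the same holds rationally.

Call $\theta\in\mathcal T_t(x)$ positive, negative or split along $\lambda$ if one of its members is. Define $\mathcal T^M_t(x)$ and its polystable elements using the groups $\mathbf G_{x,t}\cap M$. By Lemma 1.8, we get a bijection $\theta\mapsto\theta^M$ from the split elements of $\mathcal T_t(x)$ onto $\mathcal T_t^M(x)$. It commutes with restriction and with the action of $Z_{\mathsf G_x}(\lambda)$.

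**Lemma 2.2.** *Suppose that $\theta_{t+}$ is split along $\lambda$. Then $\theta\in A_t$ is positive if and only if $\theta^0=\lim\lambda(a)\theta$ exists. In that case $\theta^0$ is split, and $\theta=\theta^0\otimes\chi$ for a character $\chi$ of $V_t^-$.*

*Consequently, an element of $\mathcal T_t(x)$ is split along $\lambda$ if and only if it is fixed by $\lambda$.*

*Proof.* By Lemma 1.8(3), $A_t$ has a split element. So $\theta=\theta^0\otimes\chi^-\chi^+$, with $\theta^0$ split and $\chi^\pm\in(V_t^\pm)^*$. The point $\theta^0$ is fixed by $\lambda$, and $S$ is the product of its three weight parts. Hence the limit exists if and only if $\chi^+\in S$.

If $\chi^+\in S$, then $\theta=\theta^0\otimes\chi^-$ is positive. Conversely, if $\theta$ is positive, so is $\theta^0\otimes\chi^+$. If $e(f)\in\theta^0$, then $e(f)\otimes\chi^+$ lies above $f^-$. So $\theta^0\otimes\chi^+=\theta^0$ by Lemma 1.8(1). The last assertion follows by induction, using both $\lambda$ and $-\lambda$. ∎

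**Lemma 2.3.**

1. *A split element $\theta$ is polystable if and only if $\theta^M$ is. In particular, if split elements at $x$ and $x+\lambda$ have the same $\theta^M$, then both or neither are polystable.*
2. *If $\theta$ is polystable and positive along $\lambda$, then it is split along ${}^u\lambda$ for some $u\in U^+_{x,0}$. If the data are $\sigma$-stable, we can take $u$ rational.*

*Proof.* Both follow by induction on the level. For (1), the fiber for $M$ is $A_t^\lambda$ and the acting group is $Z_{\mathsf H_{t+}}(\lambda)$, so (I3) applies. For (2), first make $\theta_{t+}$ split. This does not change $U^+$. Then apply Lemma 2.2 and (I2). ∎

### 2.3. Linked packets

Elements $\theta\in\mathcal T_t(x)$ and $\theta'\in\mathcal T_t(x')$ are *linked* if some packet of the connected group $\mathbf G_{x,t}\cap\mathbf G_{x',t}$ lies below a member of each. By Lemma 1.3(1), their restrictions to higher levels are then linked too.

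**Lemma 2.4.** *Let $x'=x+\lambda$, and let $\theta$ and $\theta'$ be linked.*

1. *If $\theta'_{t+}$ is positive along $\lambda$, then so is $\theta$.*
2. *If $\theta'$ contains $e(f)$, then a member of $\theta$ lies above $f^+$.*

*Proof.* Put $N=\mathbf G_{x,t}$. In case (1), let $N'=\mathbf G_{x',t+}$, and let $g,g'$ be the trivial packets of $N^+,N'^+$. In case (2), let $N'=\mathbf G_{x',t}$, and let $g,g'$ be the packets $f^+$ for $N,N'$. By (2.1), $g$ is supported on $N\cap N'$. Moreover $g*g'=g'$ and $N'=(N\cap N')N'^+$.

Choose a packet $h$ of $N\cap N'$ below some $e\in\theta$ and below a member $e'$ of $\theta'_{t+}$, respectively $\theta'$. We have $\mathbf K_{x'}=\mathbf K_{x'}^+(\mathbf K_x\cap\mathbf K_{x'})$, and $\mathbf K_{x'}^+$ preserves $g'$. So after conjugating by $\mathbf K_x\cap\mathbf K_{x'}$, we may assume $g'\le e'$. Lemma 1.2 gives $h*\delta_n*g'\neq0$ for some $n\in N'$. Hence $h*g'\neq0$, and so $g\le h\le e$. ∎

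**Proposition 2.5.** *Let $\theta$ and $\theta'$ be polystable and linked. In a suitable apartment through $x$ and $x'$, both are split along $\lambda=x'-x$. If the data are $\sigma$-stable, we can take $\lambda$ rational.*

*Proof.* By induction both are split at level $t+$. By Lemma 2.4(1) and symmetry, $\theta$ is positive and $\theta'$ is negative. Make $\theta$ split by Lemma 2.3(2). The conjugating element lies in $U^+_{x,0}\subset\mathbf K_{x'}$, so it fixes both points and does not affect $\theta'$. Then treat $\theta'$ in the same way. ∎

**Proposition 2.6.** *Let $z=\mathrm{pr}(x)$. Suppose that $\theta'\in\mathcal T_t(z)$ is $\sigma_b$-stable and linked to a polystable $\theta\in\mathcal T_t(x)$. Then $\theta'$ is polystable.*

*Proof.* If $x=z$, then $\theta'=\theta$. Otherwise write $x=z+\lambda$, with $\lambda$ orthogonal to the center. By induction and Proposition 2.5, we may assume that $\theta_{t+}$ and $\theta'_{t+}$ are polystable and split.

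Then $\theta$ is negative by Lemma 2.4(1). After conjugating by $U^-_{x,0}\subset\mathbf K_z$, it is split. By Lemmas 2.4(2) and 2.2, $\theta'$ has a limit along $\lambda$, and this limit is the split element with the same $M$-part as $\theta$. It is polystable by Lemma 2.3(1), so its $\mathsf H_{t+}$-orbit is closed. The same limit is obtained from every integral cocharacter with the signs of $\lambda$, and $\lambda$ is a positive combination of such cocharacters.

Suppose that the orbit of $\theta'$ is not closed. Apply (I4) for the Frobenius $\sigma_b$. We get a rational direction $\nu$ at $z$, so $z+\epsilon\nu\in\mathcal B_b$. The conjugations in (I4) do not change the germs of the two rays at $z$. Thus these rays make an angle less than $\pi/2$. For small $\epsilon>0$, the point $z+\epsilon\nu$ is then closer to $x$ than $z$ is, a contradiction. ∎

### 2.4. Existence

**Proposition 2.7.** *Every nonzero smooth representation $\pi$ of $G(F)$ contains a polystable representation of $G_{x,0+}$ for some $x\in\mathcal B$.*

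*Proof.* Let $s$ be the infimum of the $t>0$ such that $\pi$ contains a polystable representation of some $G_{x,t}$. It is finite because $\pi$ is smooth.

We first show that the level $s+$ is attained. Take examples $(x_n,t_n)$ with $t_n\to s$. We may assume that the $x_n$ lie in one closed alcove and converge to a point $x$. Fix $t>s$ such that the filtration at $x$ has no jump in $(s,t]$. For large $n$ we have $t_n\le t$ and $\mathbf G_{x_n,t}=\mathbf G_{x,t}$.

For large $n$, any equality at $x_n$ among values of affine roots, jumps of the torus filtration and $0$ also holds at $x$. Put $\lambda=x-x_n$. Then $\lambda$ is central in $\mathsf G_{x_n}$, and its weights on each graded piece at $x_n$ have a single sign. By Lemmas 2.2 and 2.3(2) and induction, every polystable element at $x_n$ is split along $\lambda$. By Lemma 2.3(1), its split members are polystable at $x$. Since $\mathbf K_{x_n}\subset\mathbf G_{x,0}$, all its members are. So $\pi$ contains a polystable representation of $G_{x,s+}$.

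It remains to show that $s=0$. Otherwise choose an irreducible representation $\tau$ of $G_{x,s}$ in $\pi$ containing the one just found, and let $\theta$ be the orbit of $e_\tau$. No polystable representation of level $s$ occurs in $\pi$, because the filtrations are constant just below $s$. So (I4) gives a rational direction $\nu$ along which $\theta$ has a polystable limit $\theta^0$.

Put $x'=x+\epsilon\nu$ with $\epsilon>0$ small. Then $\mathbf G_{x',s}$ is the kernel of $\mathbf G_{x,s}\to V_s^-$, and $\mathbf K_x\subset\mathbf K_{x'}$. By Lemma 2.2, $\theta$ and $\theta^0$ lie above the same $\mathbf K_x$-orbit of packets of $\mathbf G_{x',s}$. This orbit is polystable at $x'$ by Lemmas 1.8(3) and 2.3(1). So the constituents of $\tau$ on $G_{x',s}$ are polystable, a contradiction. ∎

## 3. Types of supercuspidal representations

In this section, we choose the types $\pi_0$ and $\rho_0$. Unipotent subgroups are identified with their groups of rational points.

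**Definition 3.1.** An irreducible representation $\pi_0$ of $G_x$ is *polystable* if its constituents on $G_{x,0+}$ are. It is *cuspidal* if, for the unipotent radical $U$ of any proper parabolic $F$-subgroup, it has no nonzero vector fixed by $U\cap G_x$.

**Lemma 3.2.** *Let $\pi_0$ be polystable and cuspidal at $x$. Let $\tau'$ be a polystable representation of $G_{x',0+}$, with $x'\neq x$. Then $\pi_0$ and $\tau'$ have no common constituent on $H=G_{x,0}\cap G_{x',0+}$.*

*Proof.* Otherwise $e_{\tau'}$ is linked to a polystable packet at $x$. By Propositions 2.5 and 1.9, $\tau'$ is split along a rational direction $x'-x$. Since $G_{x',0+}=H\,U^+_{x',0+}$, the representation $\tau'$ is generated under $H$ by vectors fixed by $U^+_{x',0+}$. So every $H$-constituent has a nonzero vector fixed by $U^+_{x,0}\subset H$. This contradicts cuspidality. ∎

For a compact group $H$, let $\epsilon_H$ denote averaging over $H$. Let $p_\tau$ be the projector onto the $\tau$-isotypic part.

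**Lemma 3.3.** *Let $\tau$ be a polystable representation of $K=G_{x,0+}$ that is split along a rational direction $\lambda$. Put $\epsilon^\pm=\epsilon_{U^\pm_{x,0}}$. For every smooth representation $\pi$, the operator $\epsilon^+$ is injective on $\epsilon^-p_\tau\pi$.*

*Proof.* Let $\mathsf H\subset\mathsf G_x$ be the connected stabilizer of $e_\tau$. It is reductive. Let $\Gamma\subset\mathsf H(k)$ be the stabilizer of $\tau$.

Let $\nu$ be a rational cocharacter of $\mathsf H$, lifted to a rational direction. Put $\mathsf U_\nu=R_u(P_\nu)(k)\subset\mathsf H(k)$. Let $\widetilde U_\nu$ be its preimage in the $\nu$-positive part of $G_{x,0}$, and let $K_\nu^+=K\cap\widetilde U_\nu$. By Lemma 2.2 and Proposition 1.9, $\tau$ and its $\widetilde U_\nu$-conjugates are split along $\nu$. They correspond to the same representation of the centralizer of $\nu$ in $K$, so they are isomorphic. Thus $\mathsf U_\nu\subset\Gamma$. Normalizing the intertwiners to be trivial on $\tau^{K_\nu^+}$ extends $\tau$ to $\widetilde U_\nu K$.

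For generic $\nu$, the group $\mathsf U_\nu$ is a Sylow $p$-subgroup of $\Gamma$. The obstruction to extending $\tau$ to the preimage of $\Gamma$ has $p$-power order, so it vanishes. Choose an extension $\tilde\tau$. Then $\widetilde U_\nu$ acts on $\tau^{K_\nu^+}$ by a character $\psi_\nu$ of $\mathsf U_\nu$, and these characters are compatible with $\Gamma$-conjugation.

Fix a maximal split torus of $\mathsf H$ containing $\lambda$. If $\nu'$ is a small perturbation of $\nu$ in this torus, then $\psi_{\nu'}$ extends $\psi_\nu$. So the restriction of $\psi_\nu$ to the root group of $a$ is constant on the half-space $\langle a,\nu\rangle>0$. By the Bruhat decomposition, for generic $\nu$ the character $\psi_\nu$ takes equal values on $\Gamma$-conjugate elements of $\mathsf U_\nu$. By the focal subgroup theorem, it extends to a character of $\Gamma$. After twisting $\tilde\tau$, all $\psi_\nu$ are therefore trivial.

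Write $p_\tau\pi=\tilde\tau\otimes W$, with $W$ a representation of $\Gamma$. On this space,
$$\epsilon_1^\pm:=\epsilon_{\widetilde U_{\pm\lambda}}=\epsilon_{K^\pm}\otimes\epsilon_{\mathsf U_{\pm\lambda}}.$$
Howlett–Lehrer [HL94] proved that, for a finite reductive group, averaging is an isomorphism between the invariants under opposite unipotent radicals. Apply this to the representation of $\mathsf H(k)$ induced from $W$. Since $\tau$ is split, $\epsilon_1^+$ is injective on $\epsilon_1^-p_\tau\pi$.

Finally, let $u^\pm\in U^\pm_{x,0}$. If $u^+u^-$ stabilizes $e_\tau$, so do both factors, because the stabilizer is $\lambda$-stable. Hence $p_\tau\epsilon^+\epsilon^-p_\tau$ is a nonzero multiple of $\epsilon_1^+\epsilon_1^-p_\tau$. So for $v\in p_\tau\pi$, the equality $\epsilon^+\epsilon^-v=0$ implies $\epsilon_1^-v=0$, and then $\epsilon^-v=0$. ∎

**Proposition 3.4.** *Every irreducible supercuspidal representation $\pi$ is isomorphic to $\operatorname{cInd}_{G_x}^{G(F)}\pi_0$ for some polystable cuspidal $\pi_0$.*

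*Proof.* By Proposition 2.7, $\pi$ contains a polystable representation $\pi_0$ of some $G_x$. If $\pi_0$ is cuspidal, its intertwining is $G_x$ by Lemma 3.2. Its compact induction is then irreducible and equals $\pi$.

Suppose that $\pi_0$ is not cuspidal. Then $\epsilon_{U^+_{x,0}}p_\tau\pi\neq0$ for a noncentral rational direction $\lambda$ and a constituent $\tau$ of $\pi_0$ on $G_{x,0+}$. By Lemma 2.3(2) and Proposition 1.9, we may assume that $\tau$ is split. Let $\tau^0$ be the corresponding representation of $G_{x,0+}\cap M$.

For $a\geq0$, put $x_a=x+a\lambda$ and $\epsilon_a^\pm=\epsilon_{U^\pm_{x_a,0}}$. Let $\tau_a$ be the split representation at $x_a$ attached to $\tau^0$. It is polystable by Lemma 2.3(1). Put $W_a=\epsilon_a^+p_{\tau_a}\pi$, so that $W_0\neq0$.

Take $a<a'$ such that no wall is crossed strictly between $x_a$ and $x_{a'}$. Put
$$P=U^+_{x_a,0}=U^+_{x_{a'},0+},\qquad Q=U^-_{x_a,0+}=U^-_{x_{a'},0}.$$
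The description of split representations gives
$$W_a=\epsilon_P\epsilon_Qp_{\tau^0}\pi,\qquad \epsilon_Q\epsilon_Pp_{\tau^0}\pi=\epsilon^-_{a'}p_{\tau_{a'}}\pi,\qquad W_a\subset p_{\tau_{a'}}\pi .$$
The operators $\epsilon_P\epsilon_Q$ and $\epsilon_P\epsilon_Q\epsilon_P$ have the same image, because $\epsilon_P$ and $\epsilon_Q$ are orthogonal projections in a representation of a compact group. So every $w\in W_a$ equals $\epsilon_Pw'$ for some $w'\in\epsilon_{a'}^-p_{\tau_{a'}}\pi$. As $\epsilon^+_{a'}w=\epsilon^+_{a'}w'$, Lemma 3.3 shows that $\epsilon_{a'}^+\colon W_a\to W_{a'}$ is injective.

Thus a nonzero vector of $W_0$ has nonzero average over every $U^+_{x_a,0}$. It survives in the Jacquet module, a contradiction. ∎

## 4. Degeneration of chains

In this section, we study the conjugates of a chain over a valued field. This is where polystability enters the geometry.

### 4.1. Tubes in groups

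Let $C$ be a complete algebraically closed nonarchimedean field over $\bar k$, with residue field $\kappa$. For a perfectoid $C$-algebra $R$, put $\bar R=R^\circ/R^{\circ\circ}$. For an affine scheme $Y$, let $Y^\dagger$ be the proper v-sheaf $(R,R^+)\mapsto Y(R^\circ)$. The tube $]Y'[$ of a finitely presented closed subscheme $Y'$ is the open locus with reduction in $Y'(\bar R)$. A local system $\mathcal F$ on $Y'$ lifts to a local system $\mathrm{sp}^*\mathcal F$ on the tube.

In this section and in Proposition 5.3, the coefficient field is $\Lambda=\overline{\mathbb F}_\ell$. Characters, and irreducible representations of pro-$p$ groups, are identified with their reductions modulo $\ell$.

All spaces below are partially proper locally spatial diamonds. We use $R\Gamma_c$ and $Rf_!$ for the derived functors of sections with proper support, on bounded below complexes. They are computed by extension by zero, direct image along qcqs maps and filtered colimits, so they satisfy base change [Sch17, §17]. Our sheaves are overconvergent, so vanishing can be checked at geometric points of rank one. If $N$ is connected and pro-unipotent, then $N^\dagger$ is a limit of closed polydiscs and is acyclic.

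**Lemma 4.1.** *Let $H$ be a connected affine algebraic group over $\bar k$.*

1. *For a closed subgroup $Y\subset H_\kappa$ of codimension $c$, we have $R\Gamma_c(]Y[,\mathrm{sp}^*\mathcal F)\cong R\Gamma(Y,\mathcal F)[-2c]$.*
2. *Suppose that $H$ is unipotent and $\eta\in H^*(C)\setminus H^*(O_C)$. Let the group $]1[\ \subset H^\dagger$ act on a space $D$, and let $\mathcal E$ be an $\eta$-equivariant sheaf on $D$. Then $R\Gamma_c(D,\mathcal E)=0$.*

*Proof.* (1) Choose a section $\kappa\to O_C$. The tube of the base point of $H/Y$ is an open polydisc, and $]Y[$ is its product with $Y^\dagger$. Since $Y$ is smooth, $Y^\dagger$ has the cohomology of $Y$.

(2) Characters defined over $O_C$ are trivial on $]1[$, so we may twist $\eta$ by them. Filter $H/[H,H]$ by copies of $\mathbb G_a$ and take the first step on which $\eta$ is not integral. After shrinking $H$, we may assume that $\eta$ is pulled back from the Artin–Schreier sheaf $\mathcal L_\psi(cx)$, with $|c|>1$, along a quotient $H\to\mathbb G_a$.

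The Artin–Schreier covering of the disc $|x|<1$ is again an open disc, so $R\Gamma_c(]1[,\eta)=0$. The action map and the Künneth formula give
$$R\Gamma_c(]1[,\Lambda)\otimes R\Gamma_c(D,\mathcal E)\cong R\Gamma_c(]1[,\eta)\otimes R\Gamma_c(D,\mathcal E)=0.$$
The first factor on the left is nonzero, so $R\Gamma_c(D,\mathcal E)=0$. ∎

### 4.2. A dichotomy

Fix $y\in\breve{\mathcal B}$ and a polystable packet $\theta$ of $\mathbf K=\mathbf K_y$. Let $\mathfrak c$ be a chain for it, with respect to the Moy–Prasad filtration. Write $\mathbf G=\mathbf G_{y,0}$. We work modulo a sufficiently deep congruence subgroup.

Call a chain over $C$ *divergent* if one of its terms is $\mathbf G(O_C)$-conjugate to a pair $(H,\eta)$, with $H$ defined over $\bar k$ and $\eta\in H^*(C)\setminus H^*(O_C)$.

**Proposition 4.2.** *For $u\in\mathbf G(C)$, the chain ${}^u\mathfrak c$ is either divergent or equal to ${}^g\mathfrak c$ for some $g\in\mathbf G(O_C)$.*

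*Proof.* Since $O_C$ is perfect and strictly henselian, $O_C$-points of a homogeneous space lift to the group.

Let $\mathbf A$ be $\mathbf K$ or $\mathbf K\times V_t^*$, acting by conjugation and twisting. We first prove:

$(*)$ If $a\in\mathbf A(C)$ and $a\mathfrak c_t$ is not divergent, then $a\mathfrak c_t=a_0\mathfrak c_t$ for some $a_0\in\mathbf A(O_C)$.

By induction, after multiplying $a$ on the left by an integral element, it lies in the stabilizer $\mathbf A_i$ of the first $i$ terms. This group normalizes $H_{i+1}$, and $a\eta_{i+1}\in H_{i+1}^*(O_C)$ by assumption. The orbit $\mathbf A_i\eta_{i+1}$ is closed because $\mathbf A_i$ is unipotent. So $a\eta_{i+1}=a_0\eta_{i+1}$ for some $a_0\in\mathbf A_i(O_C)$, which proves $(*)$.

Now suppose that ${}^u\mathfrak c$ is not divergent. We show by induction on $t$ that, after multiplying $u$ on the left by $\mathbf G(O_C)$, its image lies in $\mathsf H_t(C)$. Suppose that it lies in $\mathsf H_{t+}(C)$. By Lemmas 1.3(3) and 1.6(1),
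$${}^u\mathfrak c_t=a\mathfrak c_t\qquad\text{for some }a\in(\mathbf K\times V_t^*)(C).$$
Indeed, these lemmas give an inclusion of algebraic subgroups of $V_t^*\rtimes\mathbf G$ over $\bar k$, which then holds on $C$-points. By $(*)$, we can take $a$ integral. So $u\theta_t$ is an $O_C$-point of $A_t$. Since $\mathsf H_{t+}\theta_t$ is closed, this point comes from $\mathsf H_{t+}(O_C)$, which completes the induction.

At the end $u$ fixes $\theta$. So ${}^u\mathfrak c$ is a $\mathbf K(C)$-conjugate of $\mathfrak c$, and we apply $(*)$ with $\mathbf A=\mathbf K$. ∎

**Corollary 4.3.** *Let $(H,\eta)$ be the last term of $\mathfrak c$, and let $u\in\mathbf G(C)$. Let $\mathcal F$ be a local system on a closed subgroup $B\subset\mathbf K_\kappa$. If*
$$R\Gamma_c\bigl({}^uH\cap\,]B[,\ {}^u\eta\otimes\mathrm{sp}^*\mathcal F\bigr)\neq0,$$
*then $R\Gamma({}^gH\cap B,{}^g\eta\otimes\mathcal F)\neq0$ for some $g\in\mathbf G(\kappa)$.*

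*Proof.* Translation by elements with trivial reduction preserves $]B[$ and $\mathrm{sp}^*\mathcal F$. So if ${}^u\mathfrak c$ were divergent, the cohomology would vanish by Lemma 4.1(2). Hence we may take $u$ integral, and Lemma 4.1(1) applies. ∎

## 5. Cohomology of the tubes

### 5.1. Review of local shtukas

In this section, we prove the main theorems.

Fix $y\in\mathcal B$, with parahoric group scheme $\mathcal G$. Let $\mathcal M_y$ be the local Shimura variety of level $G_{y,0}$ over $\mathbb C_p$. We work over $\mathbb C_p^\flat$, and $\xi$ generates the kernel of $W(O_{\mathbb C_p}^\flat)\to O_{\mathbb C_p}$. Let $\mathcal S$ be the v-sheaf of elements $\Phi\in\mathcal G(W(R^\circ)[1/\xi])$ of type $\mu$ along $\xi$. Such a $\Phi$ has a reduction $\bar\Phi\in G(W(\bar R)[1/p])$. It also defines a point of $\mathbf G_{y,0}(R)=\mathcal G(W(R))$, since $\xi$ is a unit in $W(R)$.

**Proposition 5.1.** *Let $\widetilde{\mathcal M}$ classify $\Phi\in\mathcal S$ together with a framing of the associated shtuka by $b$.*

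1. *Under left multiplication, $\mathcal S$ is a $\mathbf G_{y,0}^\dagger$-torsor over the flag variety $\mathcal F\ell_\mu$.*
2. *Under $\sigma$-conjugation, $\widetilde{\mathcal M}$ is a $\mathbf G_{y,0}^\dagger$-torsor over $\mathcal M_y$. The framing reduces to an element $g\in G(W(\bar R)[1/p])$ with $\bar\Phi=g^{-1}b\sigma(g)$. At points of rank one, the class of $g$ is the specialization to $X$.*
3. *The map $\widetilde{\mathcal M}\to\mathcal S$ is a $G_b(F)$-torsor over the open locus where $\bar\Phi$ is $\sigma$-conjugate to $b$ at every geometric point of rank one.*
4. *The pullback of $\mathcal M_\infty\to\mathcal M_y$ classifies the elements $u\in\mathbf G_{y,0}(R)$ with $\Phi=u\sigma(u)^{-1}$.*

These facts are known. Parts (1) and (2) rest on Anschütz's extension theorem [Ans22]; see [Gle21, §2] and [PR24, §§2–3], applied to the pairs $(R,R^\circ)$. Part (3) follows from [SW20, Theorem 13.2.1] and [FS21, Theorem III.4.5]. Part (4) is [SW20, Proposition 22.6.1]. The idea of comparing the torsors in (1) and (2) is Gleason's.

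For a locally closed subset $Z\subset X$, let $]Z[\ \subset\mathcal M_y$ consist of the points whose generalization of rank one specializes into $Z$. It is open when $Z$ is closed. Let $]Z[_\infty$ be its preimage in $\mathcal M_\infty$.

For quasicompact $Z$ at finite level, cohomology with $\mathbb Z_\ell$-coefficients is the derived limit of that with torsion coefficients. In general, we take the colimit over levels and quasicompact closed subsets. For $Z=X$ this is the usual cohomology, because the specialization map is spectral [Gle21, Theorem 2].

### 5.2. The stratification

Let $\mathrm{Fl}=G(\breve F)/G(\breve F)_{y,0}$. Define $\mathrm{Fl}(z,r)\subset\mathrm{Fl}$ by the conditions defining $X(z,r)$, and put $\mathcal W(y,z,r)=\,]X(z,r)[_\infty$.

**Lemma 5.2.**

1. *The set $\mathrm{Fl}(z,r)$ is $\mathbf K_z$-stable. In each connected component of $\mathrm{Fl}$, it is constructible and quasicompact.*
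2. *The pairs $(z,r)$ with $X(z,r)\neq\emptyset$ form finitely many $G_b(F)$-orbits.*
3. *The set $X^{\le r}=\{g\in X\mid d(gy,\mathcal B_b)\le r\}$ is closed, and $X^{\le r}\setminus X^{<r}$ is the topological disjoint union of the $X(z,r)$.*

*Proof.* Reflection in a wall separating two points decreases their distance. So $g\mapsto d(gy,z)$ is monotone for the Bruhat order. Thus $\{g\mid d(gy,z)\le r\}$ is closed, and it is quasicompact in each component.

The condition $\mathrm{pr}(gy)=z$ depends only on the germ at $z$ of the segment $[z,gy]$, and $\mathbf K_z$ fixes this germ. The condition can be tested against the finitely many closed alcoves of $\mathcal B_b$ containing $z$. Each test is constant on the orbits of the parahoric subgroup of that alcove. This proves (1).

The displacement $d(gy,b\sigma(gy))$ is bounded on $X$. By the finiteness theorem of Rapoport–Zink [RZ99], so is $d(gy,\mathcal B_b)$. Hence $gy$ has only finitely many possible relative positions to a closed alcove containing its projection, which gives (2).

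By (2), the points $z$ that occur form a locally finite set. So $X^{\le r}$ is a locally finite union of the closed sets $\{g\in X\mid d(gy,z)\le r\}$. These meet $X^{\le r}\setminus X^{<r}$ in the disjoint sets $X(z,r)$, which proves (3). ∎

The function $(z,r)$ on $\mathcal M_\infty$ is $G_b(F)$-equivariant. It is invariant under $G_y$ by functoriality in $\mathcal G$. It is invariant under $W_E$, which acts on $X$ through powers of $b\sigma$.

### 5.3. The types occurring in a tube

Fix $z\in\mathcal B_b$ and $w\in G(\breve F)$. The $\mathbf K_z$-orbits in $\mathbf G_{z,0}w\subset\mathrm{Fl}$ are parametrized by a flag variety of $\mathsf G_z$. Let $\Omega$ be an affine locally closed subset of a Bruhat cell of this variety, and choose a section $s\colon\Omega\to\mathbf G_{z,0}w\subset G(\breve F)$. Let $Z=X\cap\mathbf K_zs(\Omega)$.

**Proposition 5.3.** *Let $\tau$ be a polystable representation of $G_{y,0+}$, and let $\tau'$ be an irreducible representation of $G_{b,z,0+}$. Suppose that $\tau\boxtimes\tau'$ occurs in $H_c^*(]Z[_\infty,\Lambda)$. Then $e_{\tau'}$ is linked to the packet ${}^ge_{\tau^\vee}$ at $gy$, for some $g\in s(\Omega)\mathbf G_{y,0}$.*

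*Proof.* By Lemma 1.6(2), choose rational chains in $\tau$ and $\tau'$, with last terms $(H,\eta)$ and $(H',\eta')$. The $(\eta,\eta')$-isotypic part of the cohomology is nonzero.

*Step 1: removing the framing.* Embed $\Omega$ as a closed subvariety of $\mathbb A^m$. Let
$$T'\subset\widetilde{\mathcal M}\times\mathbb A^{m,\dagger}$$
be the locus where the second coordinate $\omega$ satisfies $\bar\omega\in\Omega$ and $g\in\mathbf K_zs(\bar\omega)$. Let
$$T\subset\mathcal S\times\mathbb A^{m,\dagger}$$
be the open locus where $\bar\omega\in\Omega$ and
$$\Psi:=s(\bar\omega)\,\bar\Phi\,\sigma(s(\bar\omega))^{-1}b^{-1}\in\mathbf K_z .$$
If $g=v^{-1}s(\bar\omega)$, then $\Psi=v\sigma_b(v)^{-1}$. By Lang's theorem and Proposition 5.1(3), the map $T'\to T$ is a $G_{b,z,0+}$-torsor. It is the pullback of the Lang covering of $\mathbf K_z$ along $\Psi$.

Put $B_0=\mathbf G_{y,0}\cap w^{-1}\mathbf K_zw$. This connected pro-unipotent group equals $\mathbf G_{y,0}\cap s(\bar\omega)^{-1}\mathbf K_zs(\bar\omega)$ for every $\bar\omega$. By Proposition 5.1(2), the map $T'\to\,]Z[$ is a torsor under $]B_0[\,\times\,]0[$. As a space, this connected group is the product of $B_0^\dagger$ and an open polydisc. So pulling back to $T'$ changes compactly supported cohomology only by a shift, compatibly with the group actions.

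*Step 2: adding the level structure.* Consider the finite étale covering
$$T_H=\{(\Phi,\omega,uH)\mid(\Phi,\omega)\in T,\ u^{-1}\Phi\sigma(u)\in H\}\longrightarrow T .$$
Here $uH$ is an $R$-point of $\mathbf G_{y,0}/H$, which need not be integral. Let $\mathcal E$ be the tensor product of the pullback of $\eta$ by $u^{-1}\Phi\sigma(u)$ and the pullback of $\mathcal L_{\operatorname{Ind}\eta'}$ by $\Psi$. By Step 1 and Proposition 5.1(4), we have $R\Gamma_c(T_H,\mathcal E)\neq0$.

*Step 3: left multiplication.* Consider the map
$$T_H\to\mathcal F\ell_\mu\times\mathbb A^{m,\dagger}\times(\mathbf G_{y,0}/H)^{\mathrm{an}} .$$
Some geometric fiber of rank one has nonzero cohomology. After enlarging its field $C$, choose a point $(\Phi,\omega,uH)$ on it. By Proposition 5.1(1), the other points have the form $(h\Phi,\omega,uH)$ with $h\in\mathbf G_{y,0}^\dagger$. The conditions on $h$ are $\bar h\in B_0$ and $h\in{}^uH$.

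Put $s=s(\bar\omega)$ and $B=\mathbf K_y\cap s^{-1}\mathbf K_zs$. The fiber is ${}^uH\cap\,]B[$. On it we have $\mathcal E\cong{}^u\eta\otimes\mathrm{sp}^*\mathcal F$, where $\mathcal F$ is the pullback of $\mathcal L_{\operatorname{Ind}\eta'}$ by $h\mapsto shs^{-1}\Psi$. Dividing by a deep congruence subgroup does not change the cohomology. So Corollary 4.3 gives $g_0\in\mathbf G_{y,0}(\kappa)$ with
$$R\Gamma(Y,{}^{g_0}\eta\otimes\mathcal F)\neq0,\qquad Y={}^{g_0}H\cap B .$$

*Step 4: comparison of characters.* The sheaf $\mathcal F$ is the direct image of a sheaf of rank one on the finite étale covering
$$\{(h,vH')\in Y\times\mathbf K_z/H'\mid v^{-1}shs^{-1}\Psi\,\sigma_b(v)\in H'\}\longrightarrow Y .$$
Apply Poincaré duality on $Y$, and project this covering to $\mathbf K_z/H'$. Each nonempty fiber is a coset of $Y\cap{}^{s^{-1}v}H'$. The sheaf on it is a translate of the inverse of the character ${}^{g_0}\eta\cdot{}^{s^{-1}v}\eta'$. So for some $v$, this character is trivial on the identity component.

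This condition on $(\bar\omega,g_0,v)$ is constructible, since it says that the compactly supported cohomology of the character is nonzero. So it also holds at some $\bar k$-point. The pair $(H,\eta^{-1})$ is admissible with packet $e_{\tau^\vee}$. Lemma 1.6(4) now gives the claim, with $g=s(\bar\omega)g_0$. ∎

**Theorem 5.4.** *Let $\tau$ be polystable. Suppose that $\tau\boxtimes\tau'$ occurs in $H_c^i(\mathcal W(y,z,r))$, with coefficients in $\overline{\mathbb F}_\ell$ or $\overline{\mathbb Q}_\ell$. Then $\tau'$ is polystable, and $e_{\tau'}$ is linked to ${}^ge_{\tau^\vee}$ for some $g$ with image in $\mathrm{Fl}(z,r)$.*

*Proof.* By Lemma 5.2(1), in each connected component $\mathrm{Fl}(z,r)$ has a finite stratification by sets $\mathbf K_zs(\Omega)$. With coefficients in $\overline{\mathbb F}_\ell$, excision and Proposition 5.3 give the link.

The link forces $\tau'$ to be trivial on a congruence subgroup that depends only on $\tau$ and $r$. Isotypic projectors of pro-$p$ groups are $\ell$-integral. So by dévissage and passage to the limit, the same congruence subgroup acts trivially on the $\tau$-part of the $\ell$-adic cohomology, and no other $\tau'$ occurs there.

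Inverting the characters of a chain commutes with conjugation and restriction, and it inverts twists. Hence $\tau^\vee$ is polystable. Since $\mathrm{pr}(gy)=z$ and $e_{\tau'}$ is $\sigma_b$-stable, Proposition 2.6 shows that $\tau'$ is polystable. ∎

### 5.4. Localization

**Theorem 5.5.** *Let $\pi_0$ be a polystable representation of $G_y$, and let $\rho_0$ be a polystable cuspidal representation of $G_{b,z}$. There is a $G_y\times G_{b,z}\times W_E$-equivariant spectral sequence*
$$\bigoplus_rH^i_c(\mathcal W(y,z,r))[\pi_0\boxtimes\rho_0]\ \Longrightarrow\ H^i_c(\mathcal M_\infty)[\pi_0\boxtimes\rho_0].$$

*Proof.* By Lemma 5.2, the tubes of the sets $X^{\le r}$ form a finite filtration of $\mathcal M_\infty$ by open subspaces. They are stable under $G_y\times G_b(F)\times W_E$. We get a spectral sequence
$$\bigoplus_r\bigoplus_{z'\in\mathcal B_b}H^i_c(\mathcal W(y,z',r))\ \Longrightarrow\ H_c^i(\mathcal M_\infty).$$
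Apply the exact functor $[\pi_0\boxtimes\rho_0]$.

Let $z'\neq z$. The sum over the $G_{b,z,0}$-orbit of $z'$ is induced from $G_{b,z,0}\cap G_{b,z'}$. By Theorem 5.4, all constituents of $H^i_c(\mathcal W(y,z',r))[\pi_0]$ on $G_{b,z',0+}$ are polystable. By Lemma 3.2 and Frobenius reciprocity, the induced representation has no constituent in common with $\rho_0$. So only the terms with $z'=z$ remain. ∎

Together with Proposition 3.4, applied to $G$ and $G_b$, this proves Theorem 1. Since $\pi_0$ need not be cuspidal, Theorem 5.5 also applies to the polystable representations that Proposition 2.7 finds in an arbitrary $\pi$.

**Corollary 5.6.** *Let $\tau$ be a polystable representation of $G_{y,0+}$. Suppose that every cocharacter of $\mathsf G_y$ fixing $e_\tau$ is central in $G$. Then*
$$\bigoplus_zH^i_c(\mathcal W(y,z,0))[\tau]\ \xrightarrow{\ \sim\ }\ H^i_c(\mathcal M_\infty)[\tau].$$

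*Proof.* Suppose that a stratum with $r>0$ contributes. By Theorem 5.4 and Proposition 2.5, a conjugate of $e_{\tau^\vee}$ is split along a noncentral direction. It is then fixed by a noncentral cocharacter, contrary to the assumption. So only the open subspace with $r=0$ contributes. ∎

The set $X(z,0)=\{g\in X\mid gy=z\}$ is discrete. This gives the last assertion of Corollary 3.
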